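\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks]{hyperref}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathsf}
\newcommand{\pa}{\partial}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Id}{Id}

\begin{document}
\title[Three-dimensional periodic gravity waves]{Almost Global Stability of Typical Three-Dimensional Gravity Waves on Flat Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

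\begin{abstract}
Three-dimensional periodic gravity water waves of size $\e$ are known to exist for times of order $\e^{-2}$. We prove that in infinite depth, over almost every flat torus of dimension $d\geq2$, sufficiently smooth Gaussian data of size $\e$ give solutions that exist and remain stable for times $\e^{-r}$, with $r$ arbitrary and with probability tending to one. The proof combines a normal form with scale-invariant control of small divisors, a barrier in frequency space, and the conservation of wave action beyond the barrier.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Normal forms give the longest known existence times for small solutions of many Hamiltonian partial differential equations on compact domains. Suppose that the equation contains an external parameter, such as a mass or a potential. For most values of the parameter the linear frequencies are non-resonant, and smooth solutions of size $\e$ stay small for times $\e^{-r}$ with $r$ arbitrary; see \cite{BG06}. This is called almost global existence. For water waves with a one-dimensional surface it was proved in \cite{BD18,BMM24}, with the surface tension as the parameter.

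In the absence of external parameters, the amplitudes of the initial datum can take their place. These inner parameters were used by Kuksin and P\"oschel \cite{KP96} in KAM theory, and by Bourgain \cite{B00} for the long time stability of most solutions of Schr\"odinger equations. Bernier, Faou and Gr\'ebert \cite{BFG20} introduced rational normal forms for the same purpose, and Liu and Xiang \cite{LX23} found an exact way to control the small divisors in them. Bernier and Camps \cite{BC24} treated Schr\"odinger equations on non-rectangular flat tori. Recently Bernier and Procesi \cite{BP26} constructed full-dimensional invariant tori on the circle. All these equations are semilinear.

This paper concerns the pure gravity water waves equations in infinite depth,
\begin{equation}\label{ww}
\eta_t=G(\eta)\psi,\qquad
\psi_t=-\eta-\frac12|\nabla\psi|^2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)},
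\end{equation}
on a flat torus $\mb T$ of dimension $d\geq2$. Here $\eta$ is the elevation of the surface, $\psi$ is the trace of the velocity potential, and $G(\eta)$ is the Dirichlet--Neumann operator of $\{y<\eta(x)\}$. A three-dimensional fluid corresponds to $d=2$.

For $d=1$, Berti, Feola and Pusateri \cite{BFP23} obtained the lifespan $\e^{-3}$. For $d=2$, the best lifespan that we know on a fixed torus is $\e^{-2}$, due to Zheng \cite{Z22}. Deng, Ionescu and Pusateri \cite{DIP25} study random data on large tori, and they point out that their method also stops at $\e^{-2}$ when $d=2$. With surface tension and $d=2$, the lifespans $\e^{-5/3+}$ and $\e^{-2}$ were obtained in \cite{IP19} and \cite{FMM26}. The global results on $\mb R^2$, such as \cite{IPT26}, use dispersive decay, which is absent on a torus. Our result, Theorem \ref{main}, reaches every power of $\e^{-1}$ for typical data on almost every torus.

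There are two difficulties. The first concerns the low modes. The frequencies $\sqrt{|k|}$ are resonant on every torus, for example $\sqrt{|4k|}=2\sqrt{|k|}$, so inner parameters are needed. Let $b_k$ be the typical size of the action of the mode $k$. A small divisor created by inner parameters is in general bounded below only in terms of $b_l$, where $l$ is its shortest index, and $b_l$ may be a very high power of $\e$. The second difficulty concerns the high modes. The system is quasilinear, and its transport term has higher order than its dispersion. The results \cite{BD18,BMM24,BFP23} rest on a reduction to constant coefficients up to smoothing operators. For $d\geq2$ the principal symbol of $G(\eta)$ is given by a variable metric, and no such reduction is known.

For the first difficulty we use a normal form with inner parameters, as do Liu and Xiang \cite{LX23}. They showed that the numerator of a rational monomial pays for its divisors exactly, through two inequalities that survive the iteration without loss. For a monomial with one divisor, these inequalities read
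\begin{equation}\label{LX}
|\text{numerator}|\leq b_l\cdot b_l,\qquad |\text{numerator}|\leq b_l\cdot b_k,
\end{equation}
where $k$ is any index of the numerator. The first allows one to differentiate the divisor, and the second bounds the relative change of the $k$-th action. The divisors in \cite{LX23} are built from the explicit normal form of order six, which is not available for \eqref{ww}. We therefore keep all integrable terms in the divisors, as in \cite{B00,BC24}, and we prove two scale-invariant analogues of \eqref{LX} for holomorphic functions near a torus, Propositions \ref{ctl1} and \ref{ctl2}. Since no power of the scale is lost, the iteration runs from the scale $\e^2$ down to any power of $\e$. The required twist is proved by collapsing the torus to a line, where the normal form of Dyachenko--Zakharov and Craig--Worfolk \cite{DZ94,CW95} applies. The twist of that one-dimensional normal form was used earlier in \cite{FG24} to construct quasi-periodic waves.

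For the second difficulty we do not reduce to constant coefficients, but treat three ranges of frequencies differently.
\begin{enumerate}[(1)]
\item Frequencies equal to a small power of $\e^{-1}$ are still governed by the resonant normal form. They receive almost no energy, and so they form a barrier.
\item Beyond the barrier we control a single quantity, the total wave action. It is an adiabatic invariant to all orders, however the energy moves among these modes.
\item At frequencies larger than $\e^{-2r-2}$, the growth of frequency is governed by the stretching of the surface by the flow of its particles. We add one surface particle to the Hamiltonian system before taking the normal form, and conclude that for typical data this flow stays close to a translation.
\end{enumerate}
The conservation of wave action goes back to \cite{BrG68}, and our proof of it uses the decoupling method of \cite{T75}. Straightening the transport field is a basic step in \cite{BBHM18,BFP23,FG24}. The combination of a probabilistic argument at low frequencies with an energy estimate at high frequencies appears in \cite{DIP25}.

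The paper is arranged as follows. Section \ref{s2} states the two control properties and the main theorem, and Section \ref{s3} proves the control properties. Section \ref{s4} contains the resonant normal form and the twist. In Section \ref{s5} the low modes are put in integrable normal form, and in Section \ref{s6} the measure of the excluded data is estimated. Section \ref{s7} treats the high modes. Section \ref{s8} completes the proof.

\section{Notations and main results}\label{s2}
Let $\Gamma=\ms A\mb Z^d$ be the lattice of frequencies of $\mb T$, and let $\ms Q=\ms A^T\ms A$ be its Gram matrix. Integrals over $\mb T$ are normalized, and $f=\sum_{k\in\Gamma}f_ke^{\ii k\cdot x}$. As usual $\eta$ has mean zero and $\psi$ is taken modulo constants. We identify $u=(\eta,\psi)$ with the sequence
\[
z_k=\tfrac1{\sqrt2}\big(\omega_k^{-1/2}\eta_k+\ii\,\omega_k^{1/2}\psi_k\big),\qquad \omega_k=\sqrt{|k|},\quad k\in\Gamma\setminus\{0\}.
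\]
The actions are $I_k=z_k\bar z_k$. The space $h^\sigma$ has the norm $\|u\|_\sigma^2=\sum\av k^{2\sigma}|z_k|^2$, where $\av k^2=1+|k|^2$. We put $\sigma_0=d+4$ and $\|u\|=\|u\|_{\sigma_0}$. When we speak of holomorphic maps, $z_k$ and $\bar z_k$ are independent variables. Let $\Pi_N$ and $\Pi_{>N}$ be the projections on $|k|\leq N$ and $|k|>N$. Let $\Gamma_N=\{k\in\Gamma:0<|k|\leq N\}$ and $E_N=\Pi_Nh^0$.

We write \eqref{ww} as $u_t=X(u)$. This is the system $\dot z_k=-\ii\pa_{\bar z_k}H$ with $H=\frac12\int(\psi G(\eta)\psi+\eta^2)$, and the quadratic part of $H$ is $H_2=\sum\omega_kI_k$. The vertical and horizontal velocities at the surface are
\[
B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta .
\]

\subsection{Hamiltonian functions near a torus}
We adjoin to $E_N$ the position $x$ of a particle and a conjugate variable $p$, both in $\mb C^d$. The flow of a function $f(z,\bar z,x,p)$ is given by
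\[
\dot z_k=-\ii\pa_{\bar z_k}f,\qquad \dot{\bar z}_k=\ii\pa_{z_k}f,\qquad \dot x=\pa_pf,\qquad \dot p=-\pa_xf .
\]
For $m\in\mb Z^{\Gamma_N}$ set $|m|=\sum|m_k|$, $\omega(m)=\sum m_k\omega_k$ and $j(m)=\sum m_kk$. The rotations $(z_k,\bar z_k)\mapsto(e^{\ii\varphi_k}z_k,e^{-\ii\varphi_k}\bar z_k)$ decompose a function into harmonics, $f=\sum f_m$, where $f_m$ is multiplied by $e^{\ii m\cdot\varphi}$ under the rotation. For $\mc S\subseteq\Gamma_N$ let $\av f_{\mc S}$ be the average over the angles $\varphi_k$ with $k\in\mc S$, and let $\av f=f_0$.

Fix weights $b_k=\rho_0\av k^{-2s}$ with $\rho_0,s>0$, and let $\mc A_0=\prod_{k\in\Gamma_N}[0,b_k]$.

\begin{definition}
For $\mc A\subseteq\mc A_0$, $\rho,h>0$ and $R\geq1$, the domain $D=D(\mc A;\rho,R,h)$ consists of the points for which there is $J\in\mc A$ with
\[
|I_k-J_k|<\rho,\quad |z_k|,|\bar z_k|<R\sqrt{b_k+\rho}\quad(k\in\Gamma_N),\qquad |p|<\rho,\qquad|\mathrm{Im}\,x|<h .
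\]
We write $cD$ for the domain in which all four bounds are multiplied by $c$, and $|f|_D=\sup_D|f|$.
\end{definition}

\begin{definition}
A holomorphic function $f$ that is real at real points is \emph{admissible} if
\begin{enumerate}[(1)]
\item it is invariant under $(z_k,\bar z_k,x)\mapsto(e^{-\ii k\cdot y}z_k,e^{\ii k\cdot y}\bar z_k,x+y)$ for all $y\in\mb R^d$;
\item its restriction to $p=0$ does not depend on $x$.
\end{enumerate}
It is \emph{resonant} if $f_m=0$ whenever $\omega(m)\neq0$.
\end{definition}

\begin{remark}\label{adm}
By (1), $f_m$ depends on $x$ only through the factor $e^{\ii j(m)\cdot x}$. So (2) says that $f_m$ vanishes on $p=0$ whenever $j(m)\neq0$. The flow of an admissible $\chi$ preserves $\{p=0\}$. On this set its $z$-component is the flow of $\chi|_{p=0}$, which does not depend on $x$, preserves volume and commutes with translations. If $\Phi$ is a composition of such flows, we denote the induced map of $z$ by $\Phi^0$. Composition with the flow of $\chi$ preserves admissibility. If $\chi$ is resonant, it also preserves $H_2$ and resonance.
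\end{remark}

The following two propositions resemble the two inequalities in \eqref{LX}.

\begin{proposition}\label{ctl1}
Let $D=D(\mc A;\rho,R,h)$ and $D'=D(\mc A';\rho',R',h')$, where $\mc A'\subseteq\mc A$, $R'\leq R$, $h'\leq h$ and $\rho'\leq\varrho\leq\rho/4$. Let $\mc S=\{k:b_k>\varrho\}$. Every resonant admissible function $P$ on $D$ satisfies
\[
\frac{|\av P_{\mc S}-\av P|_{D'}}{\varrho^2}\leq32\,\frac{|P|_D}{\rho^2}.
\]
\end{proposition}

\begin{proposition}\label{ctl2}
Let $\chi=\sum_{|m|\leq K}\chi_m$ be admissible on $D=D(\mc A;\rho,R,h)$, and let $w_k=b_k+\vartheta$ with $\vartheta\geq0$. At every real point of $D$ where $p=0$ and $I_j\leq2w_j$ for all $j$, the flow of $\chi$ satisfies
\[
\frac{|\dot I_k|}{w_k}\leq8K^{2s+1}\sum_m\frac{|\chi_m|_D}{\rho}.
\]
\end{proposition}

\subsection{Gravity waves on flat tori}
\begin{definition}\label{dio}
The torus $\mb T$ is \emph{generic} if for every $n$ there is $C_n$ with the following property. If $P\neq0$ is a polynomial of degree at most $n$ in the entries $(\ms Q_{ij})_{i\leq j}$, with integer coefficients bounded by $\ms H\geq2$, then $|P(\ms Q)|\geq\ms H^{-C_n}$.
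\end{definition}
Almost every positive definite $\ms Q$ defines a generic torus; see Lemma \ref{A1}. Let $\mu_\e$ be the law of the random datum
\[
z_k=\e\av k^{-s}g_k,\qquad k\in\Gamma\setminus\{0\},
\]
where the $g_k$ are independent standard complex Gaussian variables.

\begin{theorem}\label{main}
Let $d\geq2$ and let $\mb T$ be generic. For all $r\geq1$ and $\sigma\geq0$ there is $s_0$ such that the following holds for every $s\geq s_0$ and all sufficiently small $\e>0$. There is a Borel set $\mc V_\e$ with
\begin{equation}\label{meas}
\mu_\e(\mc V_\e)\geq1-\e^{1/20}
\end{equation}
such that, for $u(0)\in\mc V_\e$, the solution of \eqref{ww} exists for $|t|\leq\e^{-r}$ and satisfies there
\begin{equation}\label{stab}
\|u(t)\|_\sigma\leq2\|u(0)\|_\sigma,\qquad\sum_k\av k^{2\sigma}|I_k(t)-I_k(0)|\leq\e^{2+1/20}.
\end{equation}
Moreover, the flow of the surface particles, defined by $\pa_t\ms X=V(t,\ms X)$ and $\ms X(0,x)=x$, satisfies on the same interval
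\begin{equation}\label{lagr}
\|D_x\ms X(t,\cdot)-\Id\|_{L^\infty}\leq\e^{1/20}.
\end{equation}
\end{theorem}

\begin{remark}
The lifespan $\e^{-2}$ in \cite{Z22} holds for all small data. Theorem \ref{main} concerns typical data, and these are much smoother than the norm in which stability is proved. Rectangular tori are not generic. They carry non-trivial four-wave resonances, and we claim nothing about them.
\end{remark}

\begin{remark}
By Mahler's quantitative form of the Lindemann--Weierstrass theorem \cite{M32}, an explicit generic torus for $d=2$ is given by $\ms Q_{11}=e^{\sqrt2}$, $\ms Q_{22}=e^{\sqrt3}$, $\ms Q_{12}=e$.
\end{remark}

We use four known facts about \eqref{ww}. The first three are stated in the literature for $\mb R^d$ or for the standard torus, and their proofs do not depend on the lattice.
\begin{enumerate}
\item[(F1)] \emph{Analyticity} \cite[Theorem 1.2]{BMV22}. For every integer $\sigma\geq d+3$, the map $\eta\mapsto G(\eta)$ is analytic from a neighborhood of $0$ in $H^{\sigma-1/2}$ to $\mc L(H^{\sigma-1/2},H^{\sigma-3/2})$. Hence $X:h^\sigma\to h^{\sigma-2}$ and $V,B:h^\sigma\to H^{\sigma-3/2}$ are holomorphic and bounded near $0$.
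\item[(F2)] \emph{Shape derivative} \cite{L05}. One has $d_\eta G(\eta)[\zeta]\psi=-G(\eta)(B\zeta)-\nabla\cdot(V\zeta)$.
\item[(F3)] \emph{Local theory} (\cite{ABZ14,dP}; see also \cite[Theorem 1.3]{BFP23}). There is $\sigma_1=\sigma_1(d)$ such that, for $\sigma\geq\sigma_1$, a datum in $h^{\sigma+2}$ that is small in $h^{\sigma_1}$ gives a unique solution, continuous in $h^\sigma$. It can be continued as long as it stays small in $h^{\sigma_1}$.
\item[(F4)] \emph{The normal form on a line} (\cite{DZ94,CW95}; see \cite[Theorem 1.4]{BFP23}). For $d=1$, the formal Birkhoff normal form of order four of $H$ is $\frac12\sum_{k,l}T(k,l)I_kI_l$. In our normalization,
\begin{equation}\label{DZ}
T(k,k)=|k|^3,\qquad T(k,l)=2\,k\cdot l\,\min(|k|,|l|)\quad(k\neq l).
\end{equation}
\end{enumerate}

\section{Proof of the control properties}\label{s3}
\subsection{Proof of Proposition \ref{ctl1}}
We first note that, for $m\neq0$,
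\begin{equation}\label{three}
\omega(m)=0\ \Longrightarrow\ |m|\geq2,\qquad\qquad\omega(m)=0,\ j(m)=0\ \Longrightarrow\ |m|\geq4 .
\end{equation}
Indeed, two terms that satisfy both relations cancel each other. Three terms are excluded by the strict inequality $\omega_{k+l}<\omega_k+\omega_l$.

Let $f=\av P_{\mc S}-\av P$, so that $|f|_D\leq2|P|_D$. Fix a point of $D'$ with center $J$. Multiply $z_k,\bar z_k$ by $\lambda$ for all $k\notin\mc S$, multiply $p$ by $\lambda^2$, and let $F(\lambda)$ be the value of $f$ at the new point. If $|\lambda|^2\leq\rho/(4\varrho)$, then for $k\notin\mc S$ we have $|I_k|\leq2\varrho$ and
\[
|\lambda^2I_k-J_k|\leq\rho/2+\varrho<\rho,\qquad|\lambda z_k|,|\lambda\bar z_k|\leq R\sqrt{\rho/2},\qquad|\lambda^2p|<\rho .
\]
So the new point lies in $D$.

Expand $f$ in powers of the scaled variables. A monomial $z^a\bar z^{a'}p^c$ of this expansion belongs to the harmonic $m=a-a'$, which satisfies $m\neq0$ and $\omega(m)=0$. If $c=0$, then $j(m)=0$ by Remark \ref{adm}. In either case \eqref{three} gives $|a|+|a'|+2|c|\geq4$. Thus $F$ vanishes to order four at $0$, and the Schwarz lemma gives $|F(1)|\leq2|P|_D(4\varrho/\rho)^2$. \qed

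\subsection{Proof of Proposition \ref{ctl2}}
On $p=0$ we have $|\dot I_k|\leq K\sum|\chi_m|$, where the sum is over the $m$ with $m_k\neq0$ and $j(m)=0$. Let $\mc J=\{j:|j|\geq|k|/K\}$. For such $m$, the relation $j(m)=0$ forces $\sum_{j\in\mc J}|m_j|\geq2$. For $j\in\mc J$ we have $b_j\leq w_j\leq w:=K^{2s}w_k$.

It suffices to show that $|\chi_m|\leq8w\rho^{-1}|\chi_m|_D$ at the given point. This is clear if $8w\geq\rho$. Otherwise multiply $z_j,\bar z_j$ by $\lambda$ for all $j\in\mc J$, where $|\lambda|^2\leq\rho/(8w)$. The point stays in $D$, because $|\lambda z_j|^2\leq\rho/4$ and $J_j\leq\rho/8$. The function $\chi_m$ vanishes to order two at $\lambda=0$, and the Schwarz lemma gives the claim. \qed

\section{Resonant normal form and small divisor conditions}\label{s4}
We now fix the parameters. Let $\ell_0=\ell_0(d)$ be the number of derivatives specified before Proposition \ref{far}. By increasing them, we take $r$ and $\sigma$ to be integers with $\sigma\geq10(\sigma_0+\sigma_1+\ell_0+1)$. Set
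\begin{equation}\label{par}
\begin{gathered}
n_*=450(r+1)\sigma,\qquad K=1000n_*,\qquad q=\e^{1/15},\qquad\Lambda=\e^{-1/K},\\
\rho_n=q^n\Lambda\e^2\quad(n\in\mb Z),\qquad\rho=\rho_{n_*},\qquad\theta=\rho^{1/3}\leq\e^{10(r+1)\sigma},\qquad N=\e^{-\nu}.
\end{gathered}
\end{equation}
The weights are $b_k=\rho_0\av k^{-2s}$, as before.

The letter $C$ in an exponent denotes a constant that depends only on $\Gamma,r,\sigma$. Only finitely many of these occur, and we choose $\nu>0$ so small that $N^C\leq\Lambda^{1/4}$ for all of them. Next we choose $s_0$ as in \eqref{s0} below, and finally $\e$ is taken small. The constants in $\lesssim$ may also depend on $\nu$ and $s$. They do not depend on $\e$ or on any frequency threshold.

\subsection{Resonant normal form}
\begin{lemma}\label{res}
There is $C_0=C_0(\Gamma,K)$ with the following property. Let $n\geq2$, and let $\Sigma=\sum\pm\omega_{k_i}$ be a sum of at most $K$ terms with $k_i\in\Gamma_n$. Then either $|\Sigma|\geq n^{-C_0}$, or for every line through $0$ the terms with $k_i$ on that line add up to zero. In particular, $|k|=|k'|$ implies $k'=\pm k$.
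\end{lemma}
\begin{proof}
Write $k_i=\ms Aa_i$ with $a_i\in\mb Z^d$, and regard $\Sigma=\sum\pm(a_i^T\ms Qa_i)^{1/4}$ as a function of $\ms Q$. If this function is not identically zero, Lemma \ref{A2} gives the lower bound. Otherwise, by continuity, it vanishes at $\ms Q=\alpha\alpha^T$ for every $\alpha\in\mb R^d$. Grouping parallel vectors, we get $\sum_ac_a|\alpha\cdot a|^{1/2}\equiv0$ with pairwise non-parallel $a$. Near a point of the hyperplane $a^\perp$ that lies on none of the other hyperplanes, only one term fails to be smooth. Hence every $c_a$ is zero.
\end{proof}

Put $\kappa=4C_0+10$ and $N_0=N^{1/(2\kappa^6)}$. We choose $s_0$ so that
\begin{equation}\label{s0}
s_0\geq12\sigma,\qquad N_0^{-s_0/2}\leq\rho^6 .
\end{equation}

For $2\leq N'\leq2N$ consider the admissible Hamiltonian
\[
\mc H(z,\bar z,x,p)=H(u)+p\cdot V(u)(x),\qquad u\in E_{N'} .
\]
On $p=0$ it describes the truncated equation $u_t=\Pi_{N'}X(u)$ together with a particle that moves by $\dot x=V(u)(x)$. We give $z_k,\bar z_k$ the weight one and $p$ the weight two. Let
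\[
\mc O(\delta)=\{|z_k|,|\bar z_k|<\delta,\ |p|<\delta^2,\ |\mathrm{Im}\,x|<1/N\}.
\]

\begin{theorem}\label{rnf}
There are $\delta_0=N^{-C}$ and a composition $\Phi$ of flows of admissible polynomials such that $\Phi^{\pm1}$ are holomorphic on $\mc O(\delta_0)$ and
\[
\mc H\circ\Phi=\mc K+\mc R,\qquad\mc K=H_2+\mc K_4+\dots+\mc K_K,
\]
with the following properties.
\begin{enumerate}[(i)]
\item $\mc K_l$ is a resonant admissible polynomial of weight $l$, with coefficients bounded by $N^C$.
\item On $\mc O(\delta)$, $\delta\leq\delta_0$, the maps $\Phi^{\pm1}$ move $z$ by at most $N^C\delta^2$ and $x$ by at most $N^C\delta$, and $|\mc R|\leq N^C\delta^{K+1}$.
\item Let $w_k=b_k+\vartheta$ with $0\leq\vartheta\leq\rho$. If $y$ is a real point with $|y_k|^2\leq2w_k$ for all $k$, then $\big||\Phi^0(y)_k|^2-|y_k|^2\big|\leq qw_k$.
\item If $N'=2N$, the restriction of $\mc K_4$ to the modes in $\Gamma_N$ is
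\begin{equation}\label{Z}
Z(I,p)=\frac12\sum_{k,l}T(k,l)I_kI_l+2\sum_l|l|\,(l\cdot p)I_l+\ms c(p),
\end{equation}
where $\ms c$ is a quadratic form. For parallel $k,l$, the coefficient $T(k,l)$ is given by \eqref{DZ}. For $k\neq\pm l$ it is a fixed rational function, with rational coefficients, of $\omega_k,\omega_l,\omega_{k+l},\omega_{k-l}$. The denominator of this function does not vanish for any $k,l\in\mb R^d\setminus\{0\}$ with $k\neq\pm l$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) and (ii). By (F1), $\mc H$ is bounded and holomorphic on $\mc O(N^{-C})$, even if the strip in $x$ is doubled. The Poisson bracket of admissible polynomials of weights $l$ and $l'$ is admissible of weight $l+l'-2$. We remove the non-resonant monomials of weight $3,\dots,K$ by the usual Birkhoff steps. By \eqref{three}, nothing of weight three remains. By Lemma \ref{res}, all the polynomials involved have coefficients bounded by $N^C$. On $\mc O(\delta)$ the generating vector fields are bounded by $N^C\delta^2$, $N^C\delta$ and $N^C\delta^3$ in the directions $z$, $x$ and $p$. This gives the bounds on $\Phi^{\pm1}$. The remainder is bounded on $\mc O(\delta_0)$ and vanishes to weight $K+1$, so its bound follows from the Schwarz lemma.

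(iii). The Taylor terms of degree $l\geq2$ of $\Phi^0(y)_k$ have coefficients whose absolute values add up to at most $N^{Cl}$. Since $\Phi^0$ commutes with translations, each monomial has a factor whose index has length at least $|k|/l$. This factor is at most $l^s\sqrt{2w_k}$, and the other factors are at most $2\sqrt{\rho_0}$. Summing over $l$ gives $|\Phi^0(y)_k-y_k|\lesssim N^C\sqrt{\rho_0w_k}$, which implies (iii).

(iv). The terms of $\mc K_4$ that are quadratic in $p$ contain no $z$, and by translation invariance they contain no $x$.

The terms without $p$ form the resonant part of $H_4+\frac12\{H_3,\chi_3\}$, where $\chi_3$ removes $H_3$ and
\[
H_3=\frac12\int\eta\big(|\nabla\psi|^2-(|D|\psi)^2\big),\qquad
H_4=\frac12\int|D|\psi\,\big(\eta|D|(\eta|D|\psi)-\eta^2|D|^2\psi\big).
\]
If the four indices lie in $\Gamma_N$, the index contracted in the bracket lies in $\Gamma_{2N}$. So the truncation has no effect on these terms. By Lemma \ref{res}, a resonant quartic monomial either has four parallel indices, or has the form $z_k\bar z_{\pm k}z_l\bar z_{\pm l}$ with $k,l$ not parallel. In the first case the computation is the one-dimensional one, and (F4) applies. In the second case $j(m)=0$ forces the monomial to be $I_kI_l$.

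We have $\eta_k=\sqrt{\omega_k/2}\,(z_k+\bar z_{-k})$, $\psi_k=(z_k-\bar z_{-k})/(\ii\sqrt{2\omega_k})$ and $2k\cdot l=\omega_{k+l}^4-\omega_k^4-\omega_l^4$. In the coefficient of $I_kI_l$ with $k\neq\pm l$, each factor $\sqrt{2\omega}$ occurs twice. Hence this coefficient is a rational function as stated. Its denominator is a product of the numbers $\omega_k$, $\omega_l$, $\omega_{k\pm l}$ and $\omega_k\pm\omega_l\pm\omega_{k\pm l}$, none of which vanishes.

It remains to compute the term $p\cdot\ms v$ that is linear in $p$; the vector $\ms v$ is the Stokes drift. It is quadratic and resonant, so by Lemma \ref{res} each of its monomials involves only one pair of modes $\pm k$. We may therefore set the other modes equal to zero. On $p=0$, expand $\Phi$ by degree as $\eta_1+\eta_2+\cdots$, $\psi_1+\psi_2+\cdots$ and $x+x_1+x_2+\cdots$. Let a dot denote the derivative along the flow of $H_2$. Since $\Phi$ maps trajectories to trajectories,
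\begin{gather*}
\dot\eta_1=|k|\psi_1,\qquad\dot x_1=\nabla\psi_1,\qquad
\dot\eta_2=|D|\psi_2-\nabla\cdot(\eta_1\nabla\psi_1)-|D|(\eta_1\dot\eta_1),\\
\ms v+\dot x_2=\nabla\psi_2-\dot\eta_1\nabla\eta_1+(x_1\cdot\nabla)\nabla\psi_1 .
\end{gather*}
Write $\eta_1=\eta_++\eta_-$ with $\eta_\pm=\sqrt{2\omega_k}\,\mathrm{Re}(z_{\pm k}e^{\pm\ii k\cdot x})$. Then
\[
\nabla\psi_1=\frac k{\omega_k}(\eta_+-\eta_-),\qquad\nabla\eta_1=-\frac k{\omega_k}(\dot\eta_+-\dot\eta_-),\qquad x_1=\frac{\nabla\eta_1}{|k|}.
\]
Now average along the flow of $H_2$. The averages of $\eta_\pm^2$ and $\dot\eta_\pm^2$ are $\omega_kI_{\pm k}$ and $\omega_k^3I_{\pm k}$, which do not depend on $x$. The equation for $\eta_2$ then shows that $\nabla\psi_2$ has average zero. Also $(x_1\cdot\nabla)\nabla\psi_1=-\dot\eta_1\nabla\eta_1$. Hence $\ms v$ is the average of $2k\omega_k^{-1}(\dot\eta_+^2-\dot\eta_-^2)$, that is, $\ms v=2|k|k\,(I_k-I_{-k})$.
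\end{proof}

By (ii) and the Cauchy estimates, the vector field of $\mc R$ is smaller than $\rho^6$ at all points with $|z_k|\leq2\e^{1/2}$, $p=0$ and $|\mathrm{Im}\,x|\leq1/(2N)$.

\subsection{Small divisor conditions}
Under the flow of a function $\mc Z(I,p)$, a harmonic $f_m$ of an admissible function is multiplied by $e^{-\ii t\Omega_m[\mc Z]}$, where
\[
\Omega_m[\mc Z]=\sum_km_k(\pa_{I_k}-k\cdot\pa_p)\mc Z .
\]
These are the small divisors. The next lemma shows that each of them can be moved by the action of its shortest index.

\begin{lemma}\label{twist}
Let $0<|m|\leq K$, and let $l$ be a shortest vector in the support of $m$. Then $|\pa_{I_l}\Omega_m[Z]|\geq N^{-C}$.
\end{lemma}
\begin{proof}
By \eqref{Z}, $\pa_{I_l}\Omega_m[Z]=\sum_km_k(T(k,l)-2|l|\,k\cdot l)$. By \eqref{DZ}, the terms with $k$ parallel to $l$ and $k\neq l$ vanish. Thus
\begin{equation}\label{tw}
\pa_{I_l}\Omega_m[Z]=-m_l|l|^3+\sum_{k\nparallel l}m_k\big(T(k,l)-2|l|\,k\cdot l\big).
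\end{equation}
Keep the integer vectors $a_k=\ms A^{-1}k$ fixed, and regard the right side as a function of $\ms Q$. We claim that it is not identically zero.

Choose $\alpha\in\mb R^d$ such that $0<|\alpha\cdot a_l|<|\alpha\cdot a_k|$ for all $k\nparallel l$ in the support of $m$. A small perturbation of a suitable point of $a_l^\perp$ has this property. Let $\ms A$ tend to the rank-one matrix $e_1\alpha^T$ through invertible matrices. In the limit each such $k$ is parallel to $l$, and $|k|>|l|>0$. The rational function in Theorem \ref{rnf}(iv) is continuous at such pairs. It agrees with \eqref{DZ} at parallel pairs with rational ratio, and hence at all of them. So the sum in \eqref{tw} tends to zero, while the first term tends to $-m_l|\alpha\cdot a_l|^3\neq0$. This proves the claim.

After multiplication by the denominators, whose product is at most $N^C$, the right side of \eqref{tw} becomes a polynomial to which Lemma \ref{A2} applies.
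\end{proof}

\section{Integrable normal form}\label{s5}
Take $N'=2N$ in Theorem \ref{rnf}, and let $\mc K^N=H_2+Z+P_0$ be the restriction of $\mc K$ to the modes in $\Gamma_N$. We shall construct compact sets $\mc A_0\supseteq\mc A_1\supseteq\dots\supseteq\mc A_{n_*}=\mc A_*$. Set
\[
R_n=\Lambda^{2(n_*+1-n)},\quad h_n=4^{-n}/N,\quad D_n=D(\mc A_n;\rho_n,R_n,h_n),\quad\mc S_n=\{k:b_k>\rho_{n-1}\},
\]
and $D_*=D_{n_*}$. All terms of $P_0$ have weight at least five, so
\begin{equation}\label{P0}
|P_0|_{D_0}\leq N^CR_0^5\rho_0^{5/2}\leq q^{12}\rho_0^2 .
\end{equation}

\begin{theorem}\label{inf}
There is an injective symplectic map $\Psi:D_*\to D_0$, which is a composition of flows of admissible functions, such that
\[
\mc K^N\circ\Psi=H_2+Z_*(I,p)+W_*,\qquad|W_*|_{D_*}\leq\rho^2,
\]
with the following properties.
\begin{enumerate}[(i)]
\item $\Psi$ moves $x$ by at most $q^7$, and $\|(d\Psi)^{-1}\|\leq N^C/\rho$ on $\frac12D_*$.
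\item Let $w_k=b_k+\vartheta$ with $\vartheta\geq0$. If $Y$ is the $z$-component of a real point of $D_*$ and $|Y_k|^2\leq w_k$ for all $k$, then $\big||\Psi^0(Y)_k|^2-|Y_k|^2\big|\leq qw_k$.
\end{enumerate}
\end{theorem}

At step $n$ we remove the dependence on the angles of the modes in $\mc S_n$.

\begin{lemma}\label{iter}
Let $n<n_*$. Suppose that for $i\leq n$ the function $P_i$ is resonant and admissible on $D_i$, with $|P_i|_{D_i}\leq q^{12}\rho_i^2$. Put
\begin{gather}
\mc K^{(n)}=H_2+Z+\sum_{i<n}\av{P_i}_{\mc S_{n-1}}+P_n,\qquad Z_n=Z+\sum_{i<n}\av{P_i},\notag\\
\mc A_{n+1}=\big\{J\in\mc A_n:\ |\Omega_m[Z_n](J,0)|\geq\Lambda\rho_n\ \text{ if }|m|\leq K,\ \mathrm{supp}\,m\cap\mc S_n\neq\emptyset\big\}.\label{An}
\end{gather}
Then there is a resonant admissible function $\chi$ whose time-one flow $\phi_n$ maps $D_{n+1}$ into $D_n$ and satisfies $\mc K^{(n)}\circ\phi_n=\mc K^{(n+1)}$. Here $P_{n+1}$ is resonant and admissible, and $|P_{n+1}|_{D_{n+1}}\leq q^{12}\rho_{n+1}^2$.
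\end{lemma}
\begin{proof}
The average $\av{P_i}$ is a holomorphic function of $(I,p)$ on $\{|I-J|_\infty<\rho_i,\ |p|<\rho_i\}$ for each $J\in\mc A_i$, as one sees by taking $z_k=\bar z_k=\sqrt{I_k}$. On the set of half this size, the Cauchy estimates bound its partial derivatives in $(I,p)$ by
\begin{equation}\label{hess}
|\pa\av{P_i}|\lesssim q^{12}\rho_i,\qquad|\pa^2\av{P_i}|\lesssim q^{12}.
\end{equation}

Write $\mc K^{(n)}=H_2+Z_n+W$, where $W=P_n+\sum_{i<n}(\av{P_i}_{\mc S_{n-1}}-\av{P_i})$. For $i\leq n-3$ we apply Proposition \ref{ctl1} with $\varrho=\rho_{n-2}$, and for the other $i$ we use the assumed bound directly. This gives
\begin{equation}\label{W}
|W|_{D_n}\lesssim q^{12}\rho_{n-2}^2=q^8\rho_n^2 .
\end{equation}

Let $R'=R_n/\Lambda$ and $D'=D(\mc A_{n+1};\rho_n,R',h_n)$. Complex rotations with $|\mathrm{Im}\,\varphi_k|\leq\log\Lambda$ map $D'$ into $D_n$. Hence $|W_m|_{D'}\leq\Lambda^{-|m|}|W|_{D_n}$. There are at most $N^{Cl}$ vectors $m$ with $|m|=l$, so
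\begin{equation}\label{four}
\sum_{m\neq0}|W_m|_{D'}\leq|W|_{D_n},\qquad\sum_{|m|>K}|W_m|_{D'}\leq\Lambda^{-K/2}|W|_{D_n}\leq q^7|W|_{D_n}.
\end{equation}
Split $W-\av W_{\mc S_n}=F+F'$, where $F$ contains the harmonics with $|m|\leq K$. By \eqref{An} and \eqref{hess}, for these harmonics we have on $D'$
\[
|\Omega_m[Z_n]|\geq\Lambda\rho_n-N^C\rho_n\geq\tfrac12\Lambda\rho_n .
\]
Define $\chi=\sum_m\ii F_m/\Omega_m[Z_n]$. This function is resonant and admissible, the derivative of $Z_n$ along its flow $\phi^t$ is $-F$, and
\begin{equation}\label{chi}
\sum_m|\chi_m|_{D'}\leq q^8\rho_n .
\end{equation}

From a point of $\frac12D'$ one can move $z_k$ or $\bar z_k$ by $\rho_n/(2R'\sqrt{b_k+\rho_n})$ without leaving $D'$. Therefore on $\frac12D'$ the vector field of $\chi$ satisfies
\[
|\dot z_k|,|\dot{\bar z}_k|\lesssim q^8R'\sqrt{b_k+\rho_n},\qquad|\dot I_k|\lesssim q^8\rho_n,\qquad|\dot x|\lesssim q^8,\qquad|\dot p|\lesssim Nq^8\rho_n .
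\]
Since $Nq$ is small, $\phi^t$ maps $\frac14D'$ into $\frac12D'$ for all complex $t$ with $|t|\leq q^{-7}$. Also $D_{n+1}\subseteq\frac14D'$. The Schwarz lemma in $t$ then gives, for every bounded holomorphic $f$,
\begin{equation}\label{lie}
|f\circ\phi^t-f|_{D_{n+1}}\leq2q^7|f|_{D'}\qquad(|t|\leq1).
\end{equation}
With $\phi_n=\phi^1$ we obtain $\mc K^{(n)}\circ\phi_n=H_2+Z_n+\av W_{\mc S_n}+P_{n+1}$, where
\[
P_{n+1}=F'+(W\circ\phi^1-W)+\int_0^1(F-F\circ\phi^t)\,dt .
\]
Since $\mc S_{n-1}\subseteq\mc S_n$, this Hamiltonian is $\mc K^{(n+1)}$. By \eqref{W}, \eqref{four} and \eqref{lie}, we have $|P_{n+1}|_{D_{n+1}}\lesssim q^{15}\rho_n^2=q^{13}\rho_{n+1}^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inf}]
Start from \eqref{P0} and apply Lemma \ref{iter} $n_*$ times. Let $\Psi=\phi_0\circ\dots\circ\phi_{n_*-1}$ and $Z_*=Z_{n_*}$. The bound on $W_*$ is \eqref{W}, whose proof also applies for $n=n_*$.

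Each $\phi_n$ moves $x$ by $O(q^8)$. From a point of $\frac12D_*$ one can move any single coordinate by $\rho/4$ within $D_*$. So $\|d\Psi\|\leq N^C/\rho$ on $\frac12D_*$, and the inverse of a symplectic matrix obeys the same bound. This proves (i).

For (ii), follow the successive flows on $p=0$. By Proposition \ref{ctl2} and \eqref{chi}, we have $|\dot I_k|\lesssim q^8w_k$ as long as $I_j\leq2w_j$ for all $j$. The total time is $n_*$, so this condition persists and (ii) follows.
\end{proof}

\section{Measure estimate}\label{s6}
Under $\mu_\e$ the actions are independent, and $I_k$ is exponentially distributed with mean $b_k/\Lambda$.

\begin{lemma}\label{m1}
The probability that $(I_k)_{k\in\Gamma_N}\notin\mc A_*$ is at most $\Lambda^3q$.
\end{lemma}
\begin{proof}
The complement of $\mc A_0$ has probability at most $N^Ce^{-\Lambda}$. Fix $n$ and $m$ as in \eqref{An}, and let $l$ be a shortest vector in the support of $m$. Then $l\in\mc S_n$, that is, $b_l>\rho_{n-1}$.

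Let $J,J'\in\mc A_n$ differ only in the coordinate $l$. For $i<n$ we have
\[
|\pa\av{P_i}(J,0)-\pa\av{P_i}(J',0)|\lesssim q^{12}|J_l-J_l'| .
\]
This follows from the second bound in \eqref{hess} if $|J_l-J'_l|<\rho_i/2$, and from the first bound otherwise. Together with Lemma \ref{twist}, it gives
\[
|\Omega_m[Z_n](J,0)-\Omega_m[Z_n](J',0)|\geq N^{-C}|J_l-J'_l| .
\]
So, when the other coordinates are fixed, the values of $J_l$ excluded by $m$ form a set of diameter at most $N^C\Lambda\rho_n$. The density of $I_l$ is at most $\Lambda/b_l$. Hence the excluded probability is at most $N^C\Lambda^2q$. There are at most $N^C$ pairs $(n,m)$, and the lemma follows.
\end{proof}

Let $\mc G$ be the set of real $Y\in E_{2N}$ such that $|Y_k|^2\leq b_k$ for all $k$ and $(|Y_k|^2)_{k\in\Gamma_N}\in\mc A_*$. Put
\[
\Theta(Y)=\Phi^0\big(\Psi^0(\Pi_NY)+\Pi_{>N}Y\big).
\]
We define $\mc V_\e$ as the set of all $u$ such that
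\begin{equation}\label{V}
\Pi_{2N}u\in\Theta(\mc G),\qquad I_k\leq\av k^2b_k\ \text{ for }|k|>2N,\qquad\|u\|_0^2\geq\e^{2+1/16}.
\end{equation}

\begin{lemma}\label{m2}
The estimate \eqref{meas} holds. Every $u\in\mc V_\e$ belongs to $h^{\sigma+2}$ and satisfies
\begin{equation}\label{data}
\|u\|_\sigma^2\lesssim\rho_0,\qquad\|\Pi_{>n}u\|_\sigma\leq n^{-s/2}\leq\rho^6\quad(n\geq N_0).
\end{equation}
\end{lemma}
\begin{proof}
The map $\Theta$ is injective and preserves volume near $\mc G$. By Theorem \ref{rnf}(iii) and Theorem \ref{inf}(ii) with $\vartheta=0$, on $\mc G$ it changes each $I_k$ by at most $2qb_k$. The Gaussian density on $E_{2N}$ is proportional to $\exp(-\Lambda\sum I_k/b_k)$, so it decreases at most by the factor $\exp(-N^C\Lambda q)$. By Lemma \ref{m1}, the first condition in \eqref{V} therefore fails with probability $O(\Lambda^3q)$. The second fails with probability $O(e^{-\Lambda})$. The third fails with probability $O(\e^{1/16})$, as one sees from a single mode. This proves \eqref{meas}. Finally $I_k\leq2\av k^2b_k$ for all $k$, and \eqref{s0} gives the other assertions.
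\end{proof}

\section{Estimates of the high modes}\label{s7}
\subsection{Wave action}\label{s71}
Let $M$ be a large parameter and let $\delta\in\{0,\frac14\}$. Fix a smooth, even, positive function $\chi_0$ with $\chi_0(\xi)\geq|\xi|$ everywhere and $\chi_0(\xi)=|\xi|$ for $|\xi|\geq\frac12$. Set $[\xi]=M\chi_0(\xi/M)$. Let $S^\gamma$ be the class of symbols, periodic in $x$, such that
\[
|\pa_{t,x}^\alpha\pa_\xi^{\alpha'}c(t,x,\xi)|\lesssim[\xi]^{\gamma-|\alpha'|+\delta|\alpha|},
\]
and let $\Op(c)e^{\ii k\cdot x}=c(t,x,k)e^{\ii k\cdot x}$. We use the standard calculus of type $(1,\delta)$ \cite[Chapter 18]{H85}. Each term in the expansion of a product or a transpose gains $1-\delta$ orders, and $\Op S^0$ is bounded on $L^2$. The estimates are uniform in $M$, and each of them involves only finitely many derivatives of the symbols.

Consider real functions $\eta,V,\fa$ on $[0,T]\times\mb T$, smooth in $x$, such that
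\begin{equation}\label{hyp}
\fa\geq\tfrac12,\qquad|\pa_{t,x}^\alpha(\nabla\eta,V,\fa)|\lesssim M^{\delta|\alpha|}\quad\text{for }|\alpha|\leq\ell .
\end{equation}
Put $g_1=\big((1+|\nabla\eta|^2)[\xi]^2-(\nabla\eta\cdot\xi)^2\big)^{1/2}$, so that $g_1\geq[\xi]$. Let $L\geq1$ be given, and let $\ell$ be large in terms of $L$ and $d$. Lemma \ref{A3} provides a real symmetric operator $\ms G$ with
\begin{equation}\label{GG}
\ms G-\Op(g_1)\in\Op S^\delta,\qquad\|(G(\eta)-\ms G)\Pi_{>M}\|_{L^2\to L^2}\lesssim M^{-L}.
\end{equation}
For $U=(\zeta,\phi)$ define
\[
\mc LU=\big(-\nabla\cdot(V\zeta)+G(\eta)\phi,\ -V\cdot\nabla\phi-\fa\zeta\big),\qquad
|U|_M=\|[D]^{-1/4}\zeta\|_{L^2}+\|[D]^{1/4}\phi\|_{L^2}.
\]
Let $\mc L_M$ be the operator $\mc L$ with $\ms G$ in place of $G(\eta)$.

\begin{lemma}\label{action}
Assume \eqref{hyp} with $\ell=\ell(L,d)$ large enough. If $M$ is large and $T\leq M^L$, then every real $U\in C^1([0,T];H^2)$ satisfies
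\[
\sup_{[0,T]}|U|_M\lesssim|U(0)|_M+\int_0^T|(\pa_t-\mc L_M)U|_M\,dt .
\]
\end{lemma}
\begin{proof}
Let $\ms C\zeta=-\nabla\cdot(V\zeta)$. Its transpose for the bilinear pairing is $\ms C^T=V\cdot\nabla$. We construct a complex operator $\ms S=\ms S^T\in\Op S^{1/2}$ such that
\[
\ms R:=\ms G+\ms S\fa\ms S+\ms C\ms S+\ms S\ms C^T-\pa_t\ms S\in\Op S^{-L}.
\]
Note that $\ms C\ms S+\ms S\ms C^T=-[V\cdot\nabla,\ms S]-(\nabla\cdot V)\ms S$. This operation raises the order by only $\delta$, and so does $\pa_t$.

Start with the symmetric part of $\ii\Op(\sqrt{g_1/\fa})$. Then $\ms R\in\Op S^{1/2+\delta}$. Suppose now that $\ms R=\Op(c)$ with $c\in S^\gamma$ and $\gamma\leq\frac12+\delta$. Add to $\ms S$ the symmetric part $\ms S'$ of $\Op\big(\ii c/(2\sqrt{\fa g_1})\big)$, which has order $\gamma-\frac12\leq\delta$. We have $\ms R=\ms R^T$, and the map $\ms S'\mapsto\ms S'\fa\ms S+\ms S\fa\ms S'$ commutes with transposition. Hence $\ms S'\fa\ms S+\ms S\fa\ms S'=-\ms R$ up to order $\gamma-\frac12+\delta$. The other new terms have at most this order. So each step gains at least $\frac14$, and finitely many steps suffice.

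Write $\ms S=\ms P+\ii\ms Y$ with real symmetric operators $\ms P,\ms Y$. Both $\ms P$ and $\ms Y-\Op(\sqrt{g_1/\fa})$ lie in $\Op S^\delta$. For large $M$, the operator $\ms Y$ is therefore invertible, and $\av{\ms Yw,w}$ is comparable to $\|[D]^{1/4}w\|_{L^2}^2$. Put $y=\zeta-\ms S\phi$ and $w=\ms Y^{-1}y$. The wave action is
\[
\mc N=\av{\ms Y^{-1}y,y}=\av{\ms Y^{-1}(\zeta-\ms P\phi),\zeta-\ms P\phi}+\av{\ms Y\phi,\phi},
\]
and it is comparable to $|U|_M^2$. Let $f=(f_1,f_2)=(\pa_t-\mc L_M)U$ and $\ms K=\ms C+\ms S\fa$. The equation for $U$ and the imaginary part of the definition of $\ms R$ give
\[
\pa_ty=\ms Ky+\ms R\phi+f_1-\ms Sf_2,\qquad\pa_t\ms Y=\ms K\ms Y+\ms Y\ms K^*-\mathrm{Im}\,\ms R .
\]
In the derivative of $\mc N$ the terms containing $\ms K$ cancel:
\[
\dot{\mc N}=2\,\mathrm{Re}\av{\pa_ty,w}-\av{(\pa_t\ms Y)w,w}=2\,\mathrm{Re}\av{\ms R\phi+f_1-\ms Sf_2,w}+\av{(\mathrm{Im}\,\ms R)w,w}.
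\]
Thus $|\dot{\mc N}|\lesssim M^{-L}\mc N+|f|_M\,\mc N^{1/2}$, and Gronwall's inequality finishes the proof.
\end{proof}

\subsection{Linearization at the low modes}
In the rest of this section, $u$ is a solution of \eqref{ww} on $[0,T]$ with $T\leq\e^{-r}$. We assume that $u(0)$ satisfies \eqref{data} and that
\begin{equation}\label{boot}
\sup_{[0,T]}\|u\|_\sigma\leq\e^{1/2}.
\end{equation}
Define $\tau(n)=\sup_{[0,T]}\|\Pi_{>n}u\|$. By \eqref{boot} and interpolation,
\begin{equation}\label{interp}
\tau(n)\leq\sup_{[0,T]}\|\Pi_{>n}u\|_{-1}^{9/10}.
\end{equation}

\begin{lemma}\label{band}
Let $\mc F$ be a holomorphic map from the ball of radius $\delta_1\geq N^{-C}$ in $h^{\sigma_0}$ to $L^2$. Suppose that it is bounded by $N^C$ and commutes with translations. If $v\in E_n$ and $\|v\|\leq\delta_1/6$, then in the Fourier basis
\[
|\mc F(v)_j|\leq N^Ce^{-|j|/n},\qquad|d\mc F(v)_{jk}|\leq N^C\av k^Ce^{-|j-k|/n}.
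\]
\end{lemma}
\begin{proof}
If $v$ is translated by $y$, these two quantities are multiplied by $e^{\ii j\cdot y}$ and $e^{\ii(j-k)\cdot y}$. By analytic continuation this remains true for $|\mathrm{Im}\,y|\leq1/n$, because the translate has norm at most $\delta_1/2$. Choose $\mathrm{Im}\,y$ parallel to $j$ or to $j-k$, and use the Cauchy estimate.
\end{proof}

Let $n\geq N_0$ and $M\geq n^{9/8}$. The lemma shows that
\begin{equation}\label{negl}
\Pi_{>M}\mc F(v),\qquad\Pi_{>2M}\,d\mc F(v)\,\Pi_M,\qquad\Pi_M\,d\mc F(v)\,\Pi_{>2M}
\end{equation}
are \emph{negligible}. By this we mean that they are $O(M^{-L})$ for every $L$, in any Sobolev norms.

Now let $v(t)\in E_n$ be any $C^1$ curve with $\|v\|\lesssim\e^{1/2}$, $\|v_t\|\leq1$ and $\|u-v\|\lesssim\vartheta$. Evaluate $\eta,V,B$ at $v$, and put $\fa=1+B_t+V\cdot\nabla B$. This defines the operator $\mc L$. By Lemma \ref{band}, the last two assertions in \eqref{negl} also hold for $\mc L$ and for multiplication by $B$, in place of $d\mc F(v)$. Write $u-v=(\zeta,\psi')$, and introduce the good unknown $U=(\zeta,\psi'-B\zeta)$, as in \cite{L05}.

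\begin{lemma}\label{lin}
For $M\geq n^{9/8}$ we have, up to negligible terms,
\[
\|\Pi_{>M}(\pa_t-\mc L)U\|_{H^1}\lesssim\vartheta^2,\qquad\|\Pi_{>2M}u\|_{-1}\lesssim|\Pi_{>M}U|_M .
\]
\end{lemma}
\begin{proof}
We have $\pa_t(u-v)=dX(v)(u-v)+F$, where $F=X(v)-v_t+O(\vartheta^2)$ in $h^{\sigma_0-2}$. By (F2), the two components of $dX(v)(\zeta,\psi')$ are
\[
X_1'=G(\eta)(\psi'-B\zeta)-\nabla\cdot(V\zeta),\qquad X'_2=-\zeta-V\cdot\nabla\psi'+BX_1'+BV\cdot\nabla\zeta,
\]
the second modulo constants. Hence $(\pa_t-\mc L)U=(F_1,F_2-BF_1)$, up to a constant in the second component. The contribution of $X(v)-v_t$ to the frequencies above $M$ is negligible, which gives the first bound. The second follows from $\psi'=\phi+B\zeta$ and $\Pi_{>2M}v=0$.
\end{proof}

\subsection{The barrier}
\begin{proposition}\label{barrier}
Let $N_0\leq n\leq N^{1/\kappa}$ and $\rho^3\leq\vartheta\leq\theta$. If $\tau(n)\leq\vartheta$, then $\tau(n^\kappa)\leq\vartheta^{3/2}$.
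\end{proposition}
\begin{proof}
Put $M=n^{\kappa-1}$. Negligible terms are smaller than $\vartheta^2$, and we omit them.

1) \emph{The modes near $M$.} Apply Theorem \ref{rnf} with $N'=16M$, and restrict to $p=0$. Let $|k|>M/8$. We claim that a monomial of $\mc K$ that does not commute with $I_k$ contains, besides one factor $z_k$ or $\bar z_k$, at least two more factors with indices longer than $n^2$.

Suppose that it has at most one such factor. Since $j(m)=0$, it has exactly one, and its index $k'$ satisfies $\big||k|-|k'|\big|\leq Kn^2$. The remaining frequencies add up to some $\Sigma$ with $|\Sigma|\leq Kn$. Resonance then forces the two long factors to have opposite signs. Hence $|k-k'|\leq Kn^2$ and
\[
|\Sigma|=|\omega_k-\omega_{k'}|\leq Kn^2/\omega_k<n^{-2C_0}.
\]
By Lemma \ref{res}, $\Sigma=0$ and $k'=\pm k$. Thus $k'=k$, and the monomial commutes with $I_k$. This proves the claim.

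Let $y=(\Phi^0)^{-1}(\Pi_{N'}u)$. Comparing $u$ with $\Pi_nu$ and using \eqref{negl}, we get $\|\Pi_{>n^2}y\|\leq N^C\vartheta$. At $t=0$, \eqref{data} gives the better bound $N^C\vartheta^2$. The curve $y$ solves the Hamiltonian equations of $\mc K+\mc R$ with the additional force
\[
\mc F(u)=d(\Phi^0)^{-1}(\Pi_{N'}u)\,\Pi_{N'}\big(X(u)-X(\Pi_{N'}u)\big).
\]
Since $\mc F$ vanishes on $E_{N'}$, Taylor's formula at $\Pi_nu$ gives $\mc F(u)=d\mc F(\Pi_nu)\Pi_{>16M}u+O(N^C\vartheta^2)$. So $\|\Pi_{8M}\mc F(u)\|\leq N^C\vartheta^2$ by \eqref{negl}. Together with the claim, this yields
\[
\Big|\frac d{dt}|y_k|^2\Big|\leq N^C\vartheta^2|y_k|\qquad\text{for }M/8<|k|\leq8M .
\]
Hence $|y_k|\leq\e^{-r}N^C\vartheta^2$ for these $k$. Now expand $\Pi_{N'}u=\Phi^0(y)$ to first order at $\Pi_{n^2}y$, and use \eqref{negl} again. We obtain
\begin{equation}\label{gap}
\|(\Pi_{4M}-\Pi_{M/4})u\|\leq\e^{-r}N^C\vartheta^2 .
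\end{equation}

2) \emph{A background that is smooth in time.} Near $0$, the field $\Pi_nX$ on $E_n$ is holomorphic with Lipschitz constant $O(n^2)$. Fix a small $c>0$. For $t_i\in cn^{-2}\mb Z\cap[0,T]$, let $v_i$ be its trajectory with $v_i(t_i)=\Pi_nu(t_i)$. Then $v_i$ is holomorphic in the disc $|t-t_i|<4cn^{-2}$, with $\|v_i\|\leq2\e^{1/2}$. The curve $\Pi_nu$ solves the same equation up to $O(n^2\vartheta)$. So $\|v_i-u\|\lesssim\vartheta$ at the points of $[0,T]$ in this disc. Gluing the $v_i$ by a partition of unity at the scale $cn^{-2}$, we get $v(t)\in E_n$ with
\[
\|u-v\|\lesssim\vartheta,\qquad\|\pa_{t,x}^\alpha v\|\lesssim_\alpha\e^{1/2}n^{2|\alpha|}\quad\text{for all }\alpha .
\]
We have $n^2\leq M^{1/4}$, and $\e^{1/2}n^2$ is small. By (F1), translation invariance and the chain rule, \eqref{hyp} holds with $\delta=\frac14$ and any $\ell$. Choose $L$, independently of $\e$, such that $M^{-L}\leq\rho^6$.

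3) \emph{The modes beyond $M$.} Let $U$ be the good unknown for this $v$. Then
\begin{equation}\label{cut}
(\pa_t-\mc L_M)\Pi_{>M}U=\Pi_{>M}(\pa_t-\mc L)U+[\Pi_{>M},\mc L]U+(\mc L-\mc L_M)\Pi_{>M}U .
\end{equation}
The first and third terms on the right are bounded by Lemma \ref{lin} and \eqref{GG}. The commutator equals $\Pi_{>M}\mc L\Pi_M-\Pi_M\mc L\Pi_{>M}$. Up to negligible terms it involves only the modes of $U$ with $M/2<|k|\leq2M$, and these are controlled by \eqref{gap}. So the right side of \eqref{cut} has norm at most $\e^{-r}N^C\vartheta^2$. Also $|\Pi_{>M}U(0)|_M\lesssim\vartheta^2$ by \eqref{data}. Lemmas \ref{action} and \ref{lin} now give
\[
\|\Pi_{>2M}u\|_{-1}\leq\e^{-2r-1}\vartheta^2 .
\]
Since $2M\leq n^\kappa$ and $\vartheta\leq\e^{10(r+1)}$, the conclusion follows from \eqref{interp}.
\end{proof}

\subsection{The very high modes}
Let $\ell_0=\ell_0(d)$ be a number of derivatives that suffices, when $\delta=0$ and $L=1$, for \eqref{GG}, for Lemma \ref{action}, and for the first order symbolic calculus in the following proof.

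\begin{proposition}\label{far}
Suppose that $\tau(N)\leq\theta$. Let $\beta:[0,T]\times\mb T\to\mb R^d$ be $C^1$ in time with values in smooth functions, and put $\ms e=\pa_t\beta+(\Id+D\beta)V(u)$. Suppose that at all times
\begin{equation}\label{beta}
\|\beta\|_{C^{\ell_0+2}}\leq\e^{1/16},\qquad\|D\ms e\|_{C^{\ell_0}}\leq\e^{r+1}.
\end{equation}
Then $\sup_{[0,T]}\|\Pi_{>N}u\|_\sigma\leq\e^2$.
\end{proposition}
\begin{proof}
Let $\lambda_0=\e^{-2r-2}$ and $\lambda_{i+1}=\lambda_i^{3/2}$. We prove by induction that $\tau(\lambda_i)\leq\lambda_i^{-3\sigma}$. This is enough, because then
\[
\|\Pi_{>N}u\|_\sigma\lesssim\lambda_0^\sigma\theta+\sum_i\lambda_{i+1}^\sigma\lambda_i^{-3\sigma}\lesssim\e^3 .
\]
The case $i=0$ follows from $\tau(N)\leq\theta$.

Assume the bound for $\lambda=\lambda_i$. Take $v=\Pi_\lambda u$ and $\vartheta=\lambda^{-3\sigma}$, and let $U$ be the good unknown. By (F1) and \eqref{boot}, $\|\pa_t^ju\|_{\sigma-2j}\lesssim\e^{1/2}$ for $j\leq\ell_0+1$. Hence \eqref{hyp} holds with $\delta=0$ and $\ell=\ell_0$, uniformly in $\lambda$. Moreover $\|V(v)-V(u)\|_{C^{\ell_0+1}}\lesssim\lambda^{-1}$. So \eqref{beta} remains true, up to a constant, with $V=V(v)$ in the definition of $\ms e$.

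Let $\lambda^{5/4}\leq M\leq\lambda^{3/2}$, and put $\ms t(M)=\sup_{[0,T]}|\Pi_{>M}U|_M$. Fix a smooth function $\chi_1$ that equals $0$ on $[0,3]$ and $1$ on $[4,\infty)$. Define
\[
\Xi=(\Id+D\beta)^{-T}\xi,\qquad\mc Q=\Op\big(\chi_1(|\Xi|/M)\big).
\]
The symbol of $\mc Q$ vanishes for $|\xi|\leq2M$ and equals $1$ for $|\xi|\geq5M$. Differentiating the definition of $\ms e$ in $x$, we find
\[
\big(\pa_t+V\cdot\nabla_x-(DV^T\xi)\cdot\nabla_\xi\big)\Xi=-(\Id+D\beta)^{-T}(D\ms e)^T\,\Xi .
\]
Therefore $[\pa_t+V\cdot\nabla,\mc Q]$ has norm $O(\e^{r+1}+M^{-1})$ for $|\cdot|_M$. The commutator $[\ms G,\mc Q]$ has order $0$, while $[\fa,\mc Q]$ and $[\nabla\cdot V,\mc Q]$ have order $-1$. In view of the weights in $|\cdot|_M$, these three contribute $O(M^{-1/2})$. Since $M^{-1/2}\leq\e^{r+1}$, the whole commutator $[\pa_t-\mc L_M,\mc Q]$ has norm $O(\e^{r+1})$.

Apply $\mc Q$ to \eqref{cut}. The operator $\mc Q[\Pi_{>M},\mc L]=\mc Q\Pi_{>2M}\mc L\Pi_M$ is negligible. By Lemma \ref{lin} and \eqref{GG} with $L=1$,
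\[
|(\pa_t-\mc L_M)\mc Q\Pi_{>M}U|_M\lesssim\e^{r+1}\ms t(M)+M^{1/4}\vartheta^2 .
\]
The initial value of $\mc Q\Pi_{>M}U$ is $O(\vartheta^2)$, by \eqref{data} and $s\geq12\sigma$. Also $\Pi_{>8M}(\Id-\mc Q)$ has norm $O(M^{-1})$. Since $T\leq\e^{-r}\leq\lambda^{1/2}$, Lemma \ref{action} gives
\[
\ms t(8M)\lesssim\e\,\ms t(M)+\lambda\vartheta^2 .
\]
We start from $\ms t(\lambda^{5/4})\lesssim1$. This inequality can be iterated at least $\frac15\log_8\lambda$ times before $M$ reaches $\lambda^{3/2}/2$. For small $\e$ we get $\ms t(\lambda^{3/2}/2)\lesssim\lambda^{1-6\sigma}$. By Lemma \ref{lin} and \eqref{interp}, $\tau(\lambda^{3/2})\lesssim\lambda^{9(1-6\sigma)/10}$. This is smaller than $\lambda^{-9\sigma/2}$, and the induction is complete.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s8}
The estimate \eqref{meas} was proved in Lemma \ref{m2}. Let $u(0)\in\mc V_\e$. We treat positive times, since the argument for negative times is the same. Suppose that the solution exists on $[0,T]$, where $T\leq\e^{-r}$, and that
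\begin{equation}\label{BS}
\sup_{[0,T]}\|u\|_\sigma\leq\e^{1/2},\qquad\tau(N_0)\leq\theta .
\end{equation}
By \eqref{data} this is true for small $T$. We shall improve both bounds by a factor $\frac12$. Then (F3) and continuity show that \eqref{BS} holds with $T=\e^{-r}$.

1) \emph{Reduction to finitely many modes.} Apply Proposition \ref{barrier} six times, with $n=N_0^{\kappa^i}$ and $\vartheta=\theta^{(3/2)^i}$ for $i=0,\dots,5$. This gives
\begin{equation}\label{tail}
\tau(N^{1/2})\leq\theta^{11}=\rho^{11/3}.
\end{equation}
Let $\Phi$ be the map of Theorem \ref{rnf} with $N'=2N$, and let $y=(\Phi^0)^{-1}(\Pi_{2N}u)$. By \eqref{tail} and \eqref{negl}, $\|\Pi_{>N}y\|\leq N^C\theta^{11}$.

Let $x(t)$ be any local solution of $\dot x=V(\Pi_{2N}u)(x)$ in the complex strip $|\mathrm{Im}\,x|<h_{n_*}/8$. By \eqref{tail}, the curve $(\Pi_{2N}u,x,0)$ solves the Hamiltonian equations of $\mc H$ up to an error $N^C\theta^{11}$. Write its image under $\Phi^{-1}$ as $(y,x',0)$. We discard $\mc R$ and the modes $\Pi_{>N}y$, and conclude that
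\begin{equation}\label{approx}
(\Pi_Ny,x',0)\ \text{ solves the Hamiltonian equations of $\mc K^N$ up to an error $\rho^3$.}
\end{equation}

2) \emph{The actions.} By \eqref{V}, we have $\Pi_Ny(0)=\Psi^0(Y(0))$, where the vector $J$ of the actions of $Y(0)$ lies in $\mc A_*$. The map $\Psi^0$ is an injective local diffeomorphism. So we can write $\Pi_Ny(t)=\Psi^0(Y(t))$ as long as $\big||Y_k(t)|^2-J_k\big|<\rho/4$ for all $k$. By \eqref{approx} and Theorem \ref{inf}(i), $Y$ solves the Hamiltonian equations of $H_2+Z_*+W_*$ on $p=0$ up to an error $N^C\rho^2$. The Cauchy estimate for complex rotations bounds the angular derivatives of $W_*$ by $O(\rho^2)$. Hence
\[
\big||Y_k(t)|^2-J_k\big|\leq\e^{-r}N^C\rho^2\leq\rho^{3/2},
\]
and the representation persists on all of $[0,T]$.

Now apply Theorem \ref{inf}(ii) and Theorem \ref{rnf}(iii) with $w_k=b_k+\rho$. For the actions of $u$ we get
\begin{equation}\label{act}
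|I_k(t)-J_k|\leq2qb_k+\rho\qquad(k\in\Gamma_N).
\end{equation}
For $|k|>N_0$ we have $J_k\leq b_k\leq\rho$. Therefore $\tau(N_0)\leq N^C\rho^{1/2}+\theta^{11}\leq\theta/2$, which improves the second bound in \eqref{BS}.

3) \emph{The surface particles.} For $|\mathrm{Im}\,x''|<h_{n_*}$, let $x'$ be the position component of $\Psi(Y(t),x'',0)$, and let $x$ be the position component of $\Phi(y(t),x',0)$. Then $x-x''$ is a periodic holomorphic function of $x''$, real at real points. It is bounded by $q$, which is much smaller than $h_{n_*}$. So the map $x''\mapsto x$ has an inverse $x''=x+\beta(t,x)$ on the strip $|\mathrm{Im}\,x|<h_{n_*}/8$, with $|\beta|\leq q$.

Follow a trajectory $x(t)$ as in step 1. By \eqref{approx} and Theorem \ref{inf}, the corresponding $x''(t)$ satisfies $\dot x''=\pa_pZ_*+O(\rho)$. Here $\pa_pZ_*$ is evaluated at $p=0$ and at the actions of $Y(t)$, so it depends only on $t$. Such a trajectory passes through every point of the strip at every time. Thus
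\[
\pa_t\beta+(\Id+D\beta)V(\Pi_{2N}u)=\pa_pZ_*+O(\rho)
\]
on the strip. On the real torus, the Cauchy estimates bound $\|\beta\|_{C^{\ell_0+2}}$ by $N^Cq$, and they bound the $C^{\ell_0}$ norm of the gradient of the left side by $N^C\rho$. Interpolating between \eqref{tail} and \eqref{BS}, we also have $\|V(u)-V(\Pi_{2N}u)\|_{C^{\ell_0+1}}\leq\theta$. So \eqref{beta} holds, and Proposition \ref{far} gives $\|\Pi_{>N}u\|_\sigma\leq\e^2$.

4) \emph{Conclusion.} The last bound and \eqref{act} give
\[
\sum_k\av k^{2\sigma}|I_k(t)-I_k(0)|\lesssim q\rho_0+N^C\rho+\e^4 ,
\]
so this sum is at most $\e^{2+1/16}$. Together with \eqref{data}, this improves the first bound in \eqref{BS}. Hence all the estimates above hold up to the time $\e^{-r}$. By the last condition in \eqref{V}, both inequalities in \eqref{stab} follow, for our $\sigma$ and for every smaller non-negative one.

Finally, along the flow of the surface particles,
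\[
\frac d{dt}\big((\Id+D\beta(t,\ms X))D_x\ms X\big)=D\ms e(t,\ms X)\,D_x\ms X .
\]
By \eqref{beta} and Gronwall's inequality, $|D_x\ms X-\Id|\lesssim\e^{1/16}$ for $t\leq\e^{-r}$. This proves \eqref{lagr}. \qed

\appendix
\section{}
\begin{lemma}\label{A1}
Almost every positive definite matrix $\ms Q$ satisfies Definition \ref{dio}.
\end{lemma}
\begin{proof}
Fix $n$ and a cube in the space of symmetric matrices. By the Remez inequality, a non-zero integer polynomial of degree at most $n$ is smaller than $\gamma$ in modulus only on a subset of measure $O(\gamma^{1/n})$. The number of such polynomials with coefficients bounded by the integer $\ms H$ is at most a power of $\ms H$. Take $\gamma=\ms H^{-C_n}$ with $C_n$ large. By the Borel--Cantelli lemma, almost every $\ms Q$ satisfies the inequality for all large $\ms H$. Almost every $\ms Q$ is a zero of no such polynomial, so the remaining $\ms H\geq2$ are covered by increasing $C_n$.
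\end{proof}

\begin{lemma}\label{A2}
Let $\mb T$ be generic. Let $P$ be an integer polynomial in $l$ variables whose degree and coefficients are bounded by $l$. Let $n\geq2$ and $k_i=\ms Aa_i\in\Gamma_n$. Suppose that
\[
F(\ms Q')=P\big((a_1^T\ms Q'a_1)^{1/4},\dots,(a_l^T\ms Q'a_l)^{1/4}\big)
\]
is not identically zero on the positive definite matrices. Then $|F(\ms Q)|\geq n^{-C}$, where $C$ depends only on $\Gamma$ and $l$.
\end{lemma}
\begin{proof}
Put $w_i=(a_i^T\ms Q'a_i)^{1/4}$, and consider
\[
\prod_{\iota\in\{\pm1,\pm\ii\}^l}\big(Y-P(\iota_1w_1,\dots,\iota_lw_l)\big)=\sum_jc_j(\ms Q')Y^j .
\]
The product is an integer polynomial in $Y$ and the $w_i^4$. So each $c_j$ is an integer polynomial in the entries of $\ms Q'$, of bounded degree and with coefficients at most $n^C$. The product vanishes at $Y=F$. Let $j_0$ be the least index with $c_{j_0}\not\equiv0$. Since $F$ is a non-zero analytic function on a connected set, we may divide by $F^{j_0}$. This gives $c_{j_0}=-F\sum_{j>j_0}c_jF^{j-j_0-1}$. Hence $|c_{j_0}(\ms Q)|\leq n^C|F(\ms Q)|$, and Definition \ref{dio} bounds the left side from below.
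\end{proof}

The last lemma is the classical symbol expansion of the Dirichlet--Neumann operator. We include the proof because we need it uniformly in $M$.

\begin{lemma}\label{A3}
In the setting of Subsection \ref{s71}, assume \eqref{hyp} with $\ell=\ell(L,d)$ large enough. Then there is a real symmetric operator $\ms G$ that satisfies \eqref{GG}.
\end{lemma}
\begin{proof}
Shift the vertical variable by $\eta(x)$, so that the fluid occupies $y<0$, and put $c=1+|\nabla\eta|^2$. For $|\xi|\geq M/2$, the Laplacian of $e^{\ii\xi\cdot x}\varphi$ is $e^{\ii\xi\cdot x}(\ms L_0+\ms L_1)\varphi$, where
\[
\ms L_0=c\,\pa_y^2-2\ii(\nabla\eta\cdot\xi)\pa_y-[\xi]^2,\qquad
\ms L_1=2\ii\xi\cdot\nabla-2\nabla\eta\cdot\nabla\pa_y-(\Delta\eta)\pa_y+\Delta .
\]
Let $\alpha=(g_1+\ii\nabla\eta\cdot\xi)/c$. Let $\mc E^\gamma$ be the set of finite sums $e^{y\alpha}\sum_jy^jc_j$ with $c_j\in S^{\gamma+j}$. Then $\ms L_1$ maps $\mc E^\gamma$ into $\mc E^{\gamma+1+\delta}$. For a polynomial $P$ in $y$,
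\[
\ms L_0(e^{y\alpha}P)=e^{y\alpha}(c\,\pa_y^2P+2g_1\pa_yP).
\]
So for $f\in\mc E^\gamma$ the problem $\ms L_0\varphi=f$, $\varphi|_{y=0}=0$ has a solution in $\mc E^{\gamma-2}$. Define $\varphi_0=e^{y\alpha}$, and solve $\ms L_0\varphi_{i+1}=-\ms L_1\varphi_i$ in this way. Then $\varphi_i\in\mc E^{-i(1-\delta)}$. Put $L'=L+d+1$. A finite sum $\varphi=\sum\varphi_i$ satisfies $(\ms L_0+\ms L_1)\varphi\in\mc E^{-L'}$ and $\varphi|_{y=0}=1$. Its normal derivative is
\[
g=c\,\pa_y\varphi|_{y=0}-\ii\nabla\eta\cdot\xi\in g_1+S^\delta ,
\]
and $g(x,-\xi)=\overline{g(x,\xi)}$.

Let $E_{jk}$ be the matrix of $G(\eta)-\Op(g)$ in the Fourier basis. If $|k|\geq M/2$, apply Green's formula to $e^{\ii k\cdot x}\varphi$ and to the harmonic extension of $e^{-\ii j\cdot x}$, which is bounded by $1$. This gives $|E_{jk}|\lesssim|k|^{-L'}$ for all $j$.

Now let $|j|\geq\max(M,2|k|)$. Integration by parts in $x$ shows that $\Op(g)_{jk}$ and $\Op(g)_{kj}$ are $O(|j|^{-L'})$. By the previous estimate, so is $G(\eta)_{kj}$, and by symmetry so is $G(\eta)_{jk}$. Altogether,
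\[
|E_{jk}|\lesssim\max(|j|,|k|)^{-L'}\qquad\text{whenever }\max(|j|,|k|)\geq M .
\]
This bound is symmetric in $j$ and $k$. So it also holds for $G(\eta)-\ms G$, where $\ms G=\frac12(\Op(g)+\Op(g)^*)$, and taking the Hilbert--Schmidt norm gives \eqref{GG}.
\end{proof}

\end{document}
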